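\documentclass[11pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks,allcolors=black}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Eu}{\mathsf{E}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Beta}{Beta}
\DeclareMathOperator{\Div}{div}

\title[Global minimality of the ball]{Global Minimality of the Ball in Isoperimetric Inequalities Between Two Fractional Perimeters}
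\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Balls are conjectured to be the only minimizers of the ratio
$$\F(E)\coloneqq \frac{P_t(E)^{\frac{1}{n-t}}}{P_s(E)^{\frac{1}{n-s}}},\qquad 0<s<t\le 1,$$
where $P_\alpha$ is the fractional perimeter and $P_1$ is the classical one. We prove this among all measurable sets, with a sharp remainder in terms of the Fraenkel asymmetry, for every $s<t$ in dimensions $2\le n\le 10$. In every dimension we prove it for $t=1$, which solves a problem of Maz'ya, and for an explicit range of exponents $s<t<1$. The other pairs of exponents in dimension $n\geq 11$ remain open.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $B$ be the unit ball of $\R^n$. The fractional perimeter of order $\alpha\in(0,1)$ of a measurable set $E\subset\R^n$ is
$$P_\alpha(E)\coloneqq\int_E\int_{E^c}\frac{dx\,dy}{|x-y|^{n+\alpha}},$$
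and we write $P_1=P$ for the De Giorgi perimeter. All sets are assumed to have finite positive measure. Balls are the only minimizers of $P_\alpha$ at fixed volume \cite{AL,FS}. Moreover, by \cite{FFMMM} for $\alpha<1$ and \cite{FMP} for $\alpha=1$, if $E^*$ is a ball with $|E^*|=|E|$, then
\begin{equation}\label{quantiso}
\delta_\alpha(E)\coloneqq\frac{P_\alpha(E)}{P_\alpha(E^*)}-1\ \ge\ c(n,\alpha)A(E)^2,\qquad A(E)\coloneqq\inf_{x\in\R^n}\frac{|E\triangle(E^*+x)|}{|E|}.
\end{equation}

This paper concerns the comparison of two perimeters with each other. For $0<s<t\le1$ and $P_t(E)<\infty$, consider the scale-invariant ratio
$$\F(E)=\F_{s,t}(E)\coloneqq\frac{P_t(E)^{\frac1{n-t}}}{P_s(E)^{\frac1{n-s}}}.$$
Di Castro, Novaga, Ruffini and Valdinoci \cite{DNRV} showed that $\F$ has a minimizer, and that $\delta_s\le C\delta_t$ for some constant $C$. The conjecture is that the minimizers are exactly the balls \cite{DNRV,ACMM,FI}. Alberti, Cozzi, Massaccesi and Mirmina \cite{ACMM} proved, for $0<s<t<1$, that the ball is a strict minimizer among its small $C^1$ perturbations. They also conjectured the global inequality \eqref{maineq} below.

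The case $t=1$ is a problem of Maz'ya \cite{Mazya}. It was recently solved for $n=2$ by Frank and Ivanisvili \cite{FI} and by Lin, Yang, Yang, Yuan and Zhang \cite{LYYYZ}, and for $n=3$ by Fan, Li and Zhang \cite{FLZ}. To our knowledge it was open for $n\ge4$, and global minimality had not been established for any given pair $0<s<t<1$.

Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$ and $0<s<t\le1$. Assume one of the following:
\begin{enumerate}[label=$(\roman*)$]
\item $n\le10$;
\item $t=1$;
\item $s\,(2\sqrt n)^{-s}<t\,(2\sqrt n)^{-t}$.
\end{enumerate}
Then there is $c=c(n,s,t)>0$ such that every set $E$ with $P_t(E)<\infty$ satisfies
\begin{equation}\label{maineq}
\F(E)\ge\F(B)+c\,A(E)^2 .
\end{equation}
In particular, the minimizers of $\F$ are exactly the balls, up to null sets.
\end{theorem}

Cases $(i)$ and $(iii)$ follow from a monotonicity property of the deficits, which holds in all dimensions.

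\begin{theorem}\label{deficits}
Let $n\ge2$, and let $\kappa_n>0$ be the explicit constant \eqref{kappa}. It satisfies $\kappa_n<\log(2\sqrt n)$ for all $n$, and $\kappa_n<1$ for $n\le10$. If $0<s<t\le1$ and $P_t(E)<\infty$, then
\begin{equation}\label{deficitseq}
\frac{e^{\kappa_n s}\,\delta_s(E)}{s(n-s)}\le\frac{e^{\kappa_n t}\,\delta_t(E)}{t(n-t)} .
\end{equation}
\end{theorem}

Case $(ii)$ follows from a comparison that holds separately at each length scale. Set
$$G_E(r)\coloneqq\fint_{\Sp^{n-1}}|E\triangle(E+r\theta)|\,d\theta .$$

\begin{theorem}\label{covariogram}
Let $n\ge3$ and $P(E)=P(B)$. Then $G_E(r)\le G_B(r)$ for every $r>0$. Consequently, for every measurable $K\ge0$, balls maximize $\int_E\int_{E^c}K(|x-y|)\,dx\,dy$ at fixed perimeter.
\end{theorem}

Where we do not obtain the conjecture, we still determine the optimal constant up to a factor $1+O(\frac{\log n}{n})$.

\begin{corollary}\label{almost}
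For all $n\ge2$ and $0<s<t\le1$ we have $\inf\F\ge(2\sqrt n)^{-\frac{t-s}{n-t}}\,\F(B)$.
\end{corollary}

\subsection*{Remarks and open problems}

\begin{remark}
We do not prove the conjecture when $n\ge11$, $t<1$ and $(iii)$ fails. The restriction comes from the pointwise estimate of Section \ref{sec:weight}: one computes that $\kappa_{11}>1$. We know of no counterexample. Condition $(iii)$ holds, for instance, whenever $s<t\le1/\log(2\sqrt n)$, and whenever $s\le t(2\sqrt n)^{-t}$.
\end{remark}

\begin{remark}
Ellipsoids close to $B$ show that the exponent $2$ in \eqref{maineq} is optimal. In cases $(i)$ and $(iii)$ we prove the stronger bound $\F(E)\ge\F(B)+c\min\{\delta_t(E),1\}$. For nearly spherical sets, this and \cite[Theorem 2.1]{FFMMM} give back the $H^{\frac{1+t}{2}}$ estimate of \cite{ACMM}.
\end{remark}

\noindent\textbf{Sketch of the proof.}
We extend $\chi_E$ to a harmonic function $u$ on the hyperbolic upper half-space. By a Schwarz lemma, a suitable function $\rho$ of $u$ is $1$-Lipschitz, and it is a distance function when $E$ is a ball. We show that $\delta_\alpha(E)$ is exactly the integral of $1-|\nabla\rho|^2$ against an explicit weight. The nonnegative factor $1-|\nabla\rho|^2$ does not depend on $\alpha$, so Theorem \ref{deficits} reduces to a comparison of weights. Schwarz lemmas for hyperbolic harmonic functions go back to Burgeth \cite{Bu}. The deficit formula is modelled on the semigroup proofs of Gaussian isoperimetry \cite{BL,CK,MN}.

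For Theorem \ref{covariogram} we join $E$ to $E+r\theta$ by a path of sets that are translated while they move by mean curvature. A sharp Willmore-type inequality shows that, on average over $\theta$, this path is no longer in $L^1$ than the corresponding path of balls, and the latter is a geodesic. A different deformation, the parallel flow, was used for planar convex sets in \cite{LYYYZ}.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} introduces the harmonic extension. The deficit formula is proved in Section \ref{sec:formula}, and its weight is studied in Section \ref{sec:weight}. Section \ref{sec:flow} contains the Willmore-type inequality and the flow argument. The main results are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $m\coloneqq n-1$. Let $\Hy\coloneqq\R^n\times(0,\infty)$, with points $X=(x,y)$ and metric $y^{-2}(dx^2+dy^2)$. Writing $\D\coloneqq y\partial_y$, its volume, gradient and Laplacian are
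$$dV=y^{-n-1}dx\,dy,\qquad \nabla=(y\nabla_x,\D),\qquad \Delta=y^2\Delta_x+\D^2-n\D .$$
For $z\in\R^n$ put
$$Q(X,z)\coloneqq\frac{y^2+|x-z|^2}{2y},\qquad \omega_X(z)\coloneqq-\nabla\log Q(X,z)=\frac{\big(2y(z-x),\,|z-x|^2-y^2\big)}{|z-x|^2+y^2}.$$
Thus $\omega_X\colon\R^n\to\Sp^n$ is an inverse stereographic projection, with conformal factor $1/Q$. If $X'$ lies at distance $\tau$ from $X$ in the unit direction $e$, then
\begin{equation}\label{shift}
Q(X',z)=Q(X,z)\big(\cosh\tau-\sinh\tau\;e\cdot\omega_X(z)\big).
\end{equation}
Hence $Q^{-n}$ is harmonic in $X$, and its gradient and Hessian are $O(Q^{-n})$.

Let $\sigma$ be the uniform probability measure on $\Sp^n$. The harmonic extension of $\chi_E$ is
$$u(X)\coloneqq\frac1{|\Sp^n|}\int_EQ(X,z)^{-n}\,dz=\sigma\big(\omega_X(E)\big)\in(0,1).$$
We define $\rho\colon\Hy\to\R$ by $u=\Psi(\rho)$, where
$$\Psi(a)\coloneqq\sigma\big(\{\omega_{n+1}>\tanh a\}\big)=\frac{|\Sp^m|}{|\Sp^n|}\int_a^\infty\sech^n\tau\,d\tau .$$

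\begin{lemma}\label{schwarz}
Let $|E|=|B|$. Then, everywhere in $\Hy$,
$$\Delta\rho=n\tanh\rho\,|\nabla\rho|^2,\qquad |\nabla\rho|\le1,\qquad y\le e^{\rho}.$$
If $E$ is a ball, then $|\nabla\rho|\equiv1$.
\end{lemma}

\begin{proof}
The first relation is $\Delta\Psi(\rho)=0$. Next, $\nabla u(X)=n\int_{\omega_X(E)}\omega\,d\sigma$. Among subsets of $\Sp^n$ of measure $\Psi(a)$, the norm of this vector is largest for caps, where it equals $|\Psi'(a)|$. This gives $|\nabla\rho|\le1$. Equality holds when $E$ is a ball, because $\omega_X(E)$ is then a cap.

Finally, $Q(X,z)^{-n}$ decreases with $|z-x|$, so $u(X)\le\sigma(\omega_X(B+x))$. The set $\omega_X(B+x)$ is the cap $\{\omega_{n+1}<-\tanh\log y\}$, which has measure $\Psi(\log y)$. Since $\Psi$ is decreasing, $\rho\ge\log y$.
\end{proof}

We shall use the following standard fact. If $0<t\le1$ and $P_t(E)<\infty$, there are bounded open sets $E_k$ with smooth boundary such that
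\begin{equation}\label{approx}
|E_k\triangle E|\to0,\qquad P_t(E_k)\to P_t(E).
\end{equation}
They are obtained as level sets of smooth approximations of $\chi_E$, by the coarea formula and Sard's theorem.

\section{An exact formula for the isoperimetric deficit}\label{sec:formula}

Fix $\alpha\in(0,1)$, and set $p\coloneqq1-\alpha$ and $q\coloneqq n-\alpha=m+p$. Let $\mathrm B_p$ be the value of the Beta function at $(\frac p2,\frac{n+1-p}2)$. For $w\in(0,1]$ define
\begin{gather*}
I_p(w)\coloneqq\frac1{\mathrm B_p}\int_0^w\mu^{\frac p2-1}(1-\mu)^{\frac{m-p}2}d\mu,\\
j_p(w)\coloneqq w^{-\frac p2}I_p(w)=\frac1{\mathrm B_p}\int_0^1\mu^{\frac p2-1}(1-\mu w)^{\frac{m-p}2}d\mu .
\end{gather*}
Then $I_p$ is increasing, $j_p$ is decreasing, and $I_p(1)=j_p(1)=1$. We denote by $\Beta(a,b)$ the probability measure on $(0,1)$ with density proportional to $T^{a-1}(1-T)^{b-1}$. Let $T$ have law $\Beta(\frac{1+p}2,\frac{m+p}2)$, and set
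\begin{equation}\label{hdef}
h_\alpha(\rho)\coloneqq\sech^q\!\rho\;\Ex\,j_p(w),\qquad w=w(T,\rho)\coloneqq1-(1-T)\sech^2\!\rho .
\end{equation}

\begin{lemma}\label{ode}
The function $h=h_\alpha$ is smooth, positive and even. It satisfies $h\cosh^q\!\rho\to1$ as $|\rho|\to\infty$, and $|h'|+|h''|\le Ch$. Moreover, for some constant $b>0$,
\begin{equation}\label{odeeq}
h''+n\tanh\rho\;h'+\alpha q\,h=-b\sech^{2n}\!\rho .
\end{equation}
\end{lemma}

\begin{proof}
The limit follows from $j_p(1)=1$. Put $S\coloneqq\sinh\rho$, so that $w=\frac{T+S^2}{1+S^2}$. The substitution $\mu=\frac{\lambda(T+S^2)}{1+\lambda S^2}$ in $I_p(w)$ gives
$$h=\sech^m\!\rho\;F(S),\qquad F(S)\coloneqq\frac1{\mathrm B_p}\int_0^1\lambda^{\frac p2}f(\lambda)\,K\,\frac{d\lambda}\lambda,\qquad K\coloneqq(1+\lambda S^2)^{-\frac{n+1}2},$$
where, by Euler's integral,
$$f(\lambda)\coloneqq\Ex\,(1-\lambda T)^{\frac{m-p}2}={}_2F_1\Big(\frac{1+p}2,\frac{p-m}2;\frac n2+p;\lambda\Big).$$
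Smoothness and the bounds on $h',h''$ follow, since $|\partial_\rho K|+|\partial_\rho^2K|\le CK$.

The left-hand side of \eqref{odeeq} equals $\sech^m\!\rho\;\mathcal LF$, with
$$\mathcal L\coloneqq\partial_S^2+(S\partial_S+p)(S\partial_S+2-n-p).$$
Let $\Eu\coloneqq2\lambda\partial_\lambda$. We have $S\partial_SK=\Eu K$ and $\partial_S^2K=-\lambda(\Eu+1)(\Eu+n+1)K$. Therefore
\begin{align*}
\mathcal LK&=\big[(\Eu+p)(\Eu+2-n-p)-\lambda(\Eu+1)(\Eu+n+1)\big]K\\
&=(1-\lambda)\Eu^2K+\big(2-n-(n+2)\lambda\big)\Eu K-\big(p(n-2+p)+(n+1)\lambda\big)K .
\end{align*}
Comparing the coefficients of the power series, one sees that $g\coloneqq\lambda^{p/2}f$ solves the adjoint equation with respect to $d\lambda/\lambda$, namely
$$(\Eu-p)(\Eu+n+p-2)g=(\Eu-1)(\Eu-n-1)(\lambda g).$$
Hence integration by parts in $\lambda$ leaves only boundary terms. Those at $\lambda=0$ vanish. At $\lambda=1$ we have $f(1)>0$ and $(1-\lambda)f'(\lambda)\to0$, and we obtain
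$$\mathcal LF=-\frac{4mf(1)}{\mathrm B_p}\,(1+S^2)^{-\frac{n+1}2}.$$
This is \eqref{odeeq}.
\end{proof}

\begin{proposition}\label{formula}
Let $E$ be a bounded open set with smooth boundary and $|E|=|B|$. Then
$$\frac{\delta_\alpha(E)}{\alpha(n-\alpha)}=\int_\Hy\Lambda_\alpha(y,\rho)\,\big(1-|\nabla\rho|^2\big)\,dV,$$
where
$$\Lambda_\alpha(y,\rho)\coloneqq\frac{\Gamma(q)}{2^{q+1}\pi^{\frac n2}\,\Gamma(\frac n2+p)}\;y^q\,h_\alpha(\rho).$$
\end{proposition}

\begin{proof}
\textit{Step 1.} By Lemmas \ref{schwarz} and \ref{ode}, with $b'\coloneqq b\,|\Sp^n|^2/|\Sp^m|^2$,
\begin{equation}\label{pde}
(\Delta+\alpha q)\,h(\rho)=\alpha q\,h(\rho)\big(1-|\nabla\rho|^2\big)-b'|\nabla u|^2 .
\end{equation}
The gradient and Hessian of $u$ are $O(\min\{u,1-u\})$, and $\min\{u,1-u\}$ is comparable to $\sech^n\!\rho$. So the gradient and Hessian of $\rho$ are bounded, and those of $h(\rho)$ are $O(h(\rho))$. For large $|x|$ we have $\sech\rho\le Cy/|x|^2$, and $2q>n$. We may therefore integrate \eqref{pde} in $x$, and the term $\Delta_x h(\rho)$ integrates to zero.

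Put $N(y)\coloneqq y^{-\alpha}\int_{\R^n}h(\rho)\,dx$. Since $\D^2-n\D+\alpha q=(\D-\alpha)(\D-q)$, we get
\begin{equation}\label{strip}
\Big[\D N-(q-\alpha)N\Big]_{y_1}^{y_2}=\int_{\{y_1<y<y_2\}}y^q\Big(\alpha q\,h(\rho)\big(1-|\nabla\rho|^2\big)-b'|\nabla u|^2\Big)\,dV .
\end{equation}

\textit{Step 2.} We compute the boundary terms. The formula for $u$ gives
$$\sech\rho\le C\min\{1,\,y/\dist(x,\partial E)\}.$$
Since $q>1$ and $\partial E$ is smooth, this bound and the one for large $|x|$ yield $N(y)\le Cy^{1-\alpha}$ for $y\le1$. Also $|\D N|\le CN$. Thus the term at $y_1$ vanishes as $y_1\to0$.

As $y\to\infty$, we have $u\sim\frac{|B|}{|\Sp^n|}Q(X,0)^{-n}$ uniformly in $x$. Moreover $\Psi(a)\sim\frac{|B|}{|\Sp^n|}\sech^na$ as $a\to\infty$. Hence $\sech\rho\sim Q(X,0)^{-1}$ uniformly in $x$, and
$$N(y)\to L\coloneqq\int_{\R^n}\Big(\frac2{1+|\zeta|^2}\Big)^qd\zeta,\qquad (q-\alpha)L=\frac{2^{q+1}\pi^{\frac n2}\,\Gamma(\frac n2+p)}{\Gamma(q)} .$$
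By the mean value theorem, $\D N(y_2)\to0$ along some sequence $y_2\to\infty$.

\textit{Step 3.} The Fourier transform of $u$ in $x$ has the form $k(y|\xi|)\hat\chi_E(\xi)$, and $P_\alpha(E)$ is a multiple of $\int|\xi|^\alpha|\hat\chi_E|^2d\xi$. By Plancherel's theorem,
$$b'\int_\Hy y^q|\nabla u|^2dV=b'\iint y^{1-\alpha}\big(|\nabla_xu|^2+|\partial_yu|^2\big)\,dx\,dy=C_\alpha P_\alpha(E),$$
with $C_\alpha\in(0,\infty]$ independent of $E$. For $E=B$ we have $|\nabla\rho|\equiv1$, so \eqref{strip} gives $C_\alpha P_\alpha(B)=(q-\alpha)L$. In particular $C_\alpha$ is finite. For general $E$, \eqref{strip} then gives
$$C_\alpha P_\alpha(E)=(q-\alpha)L+\alpha q\int_\Hy y^qh(\rho)\big(1-|\nabla\rho|^2\big)\,dV .$$
Dividing the two identities concludes the proof.
\end{proof}

\section{Monotonicity of the weight}\label{sec:weight}

For $w,z\in[0,1]$, and $T_0$ with law $\Beta(\frac12,\frac m2)$, define
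$$\ell(w)\coloneqq\frac12\int_0^{1-w}\frac{1-\zeta^{m/2}}{1-\zeta}\,d\zeta,\qquad \Pi_n(z)\coloneqq\Ex\,\ell\big(1-(1-T_0)z\big),$$
and set
\begin{equation}\label{kappa}
\kappa_n\coloneqq\max_{0\le v\le1}\Big\{\log(1+\sqrt v)+\Pi_n(1-v)\Big\}-\frac1{2n}.
\end{equation}

\begin{proposition}\label{weight}
If $0<y\le e^\rho$, then $\alpha\mapsto e^{\kappa_n\alpha}\Lambda_\alpha(y,\rho)$ is nondecreasing on $(0,1)$.
\end{proposition}

We repeatedly use Chebyshev's inequality in the following form. Multiplying a probability measure on an interval by a nondecreasing positive density raises the mean of every nondecreasing function, and a nonincreasing density lowers it. We write $\psi=\Gamma'/\Gamma$.

\begin{lemma}\label{jlemma}
For $p\in(0,1)$ and $w\in(0,1]$ we have $\partial_p\log j_p(w)\le\ell(w)$.
\end{lemma}

\begin{proof}
Let $x\coloneqq\log\frac w{1-w}$ and $k(x)\coloneqq(1+e^x)^{-\frac{n+1}2}$. Then $I_p=\mathrm B_p^{-1}\int_{-\infty}^xe^{p\xi/2}k(\xi)\,d\xi$, so
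$$\partial_x\log I_p=\frac{k(x)}{\Upsilon},\qquad \Upsilon\coloneqq\int_0^\infty e^{-p\tau/2}k(x-\tau)\,d\tau\le\frac2p .$$
Since $k(x-\tau)$ increases with $\tau$,
$$-2\,\partial_p\Upsilon=\int_0^\infty\tau e^{-p\tau/2}k(x-\tau)\,d\tau\ge\frac2p\,\Upsilon\ge\Upsilon^2 .$$
Thus $\partial_x\partial_p\log I_p\ge k(x)/2$. Integrating from $x$ to $\infty$, where $I_p=1$, gives
$$\partial_p\log I_p(w)\le-\frac12\int_w^1\frac{(1-\mu)^{m/2}}\mu\,d\mu=\ell(w)+\frac12\log w.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
We must show that $\partial_p\log\Lambda_{1-p}\le\kappa_n$. By \eqref{hdef} and the duplication formula for $\Gamma(m+p)$,
$$\Lambda_{1-p}=c_n\,(y\sech\rho)^{m+p}\;\frac{\Gamma(\frac{n+p}2)}{\Gamma(\frac{1+p}2)}\int_0^1T^{\frac{p-1}2}(1-T)^{\frac{m+p}2-1}j_p(w)\,dT,$$
with $c_n$ independent of $p$. Let $\Ex_*$ denote the mean under the probability measure proportional to the integrand. Lemma \ref{jlemma} gives
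\begin{equation}\label{derivative}
\begin{split}
\partial_p\log\Lambda_{1-p}\le{}&\log(y\sech\rho)+\tfrac12\psi\big(\tfrac{n+p}2\big)-\tfrac12\psi\big(\tfrac{1+p}2\big)\\
&+\Ex_*\big[\tfrac12\log T+\ell(w)\big]+\tfrac12\Ex_*\log(1-T).
\end{split}
\end{equation}
Both $w=\tanh^2\!\rho+T\sech^2\!\rho$ and $T/w$ are nondecreasing in $T$.

Relative to $\Beta(\frac{1+p}2,\frac m2)$, whose mean we denote by $\Ex_1$, our measure has a density proportional to $(1-T)^{p/2}j_p(w)$, which is nonincreasing. The function
$$\tfrac12\log T+\ell(w)=\tfrac12\log\frac Tw-\frac12\int_w^1\frac{(1-\mu)^{m/2}}\mu\,d\mu$$
is nondecreasing in $T$. Hence
$$\Ex_*\big[\tfrac12\log T+\ell(w)\big]\le\tfrac12\psi\big(\tfrac{1+p}2\big)-\tfrac12\psi\big(\tfrac{n+p}2\big)+\Ex_1\ell(w).$$
Since $\ell(w)$ is nonincreasing in $T$, comparison with $\Beta(\frac12,\frac m2)$ gives $\Ex_1\ell(w)\le\Pi_n(\sech^2\!\rho)$.

Relative to $\Beta(\frac12,\frac{m+p}2)$, our measure has a density proportional to $(T/w)^{p/2}I_p(w)$, which is nondecreasing. Hence
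$$\Ex_*\log(1-T)\le\psi\big(\tfrac{m+p}2\big)-\psi\big(\tfrac{m+p+1}2\big)\le-\frac1{m+p}\le-\frac1n,$$
where we used the concavity of $\psi$ and $\psi(a+1)=\psi(a)+1/a$.

Finally, $y\sech\rho\le e^\rho\sech\rho\le1+|\tanh\rho|$. Inserting these bounds in \eqref{derivative} and putting $v=\tanh^2\!\rho$ proves the claim.
\end{proof}

\begin{lemma}\label{numbers}
We have $0<\kappa_n<\log(2\sqrt n)$ for all $n\ge2$, and $\kappa_n<1$ for $n\le10$.
\end{lemma}

\begin{proof}
Taking $v=1$ gives $\kappa_n\ge\log2-\frac14>0$. Since $\psi'(a)\le(a-\frac12)^{-1}$, we have
$$\Pi_n\le\ell(0)=\tfrac12\big(\psi(\tfrac{n+1}2)-\psi(1)\big)\le\tfrac12\log n,$$
which gives the general upper bound.

The integrand of $\ell$ increases with $m$, and $1-T_0$ increases stochastically with $m$. So $\kappa_n$ is nondecreasing in $n$, and it remains to treat $n=10$. In this case the integrand of $\ell$ is increasing in $\zeta$, so $\Pi_{10}$ is convex. From $\zeta^{-1/2}\ge1+\frac12(1-\zeta)$ we get
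$$\frac{1-\zeta^{9/2}}{1-\zeta}\le1+\zeta+\zeta^2+\zeta^3+\zeta^4-\frac12\zeta^5 .$$
Using $\Ex(1-T_0)^k=\prod_{i=0}^{k-1}\frac{9+2i}{10+2i}$, we obtain
$$\Pi_{10}(z)\le0.45z+0.2063z^2+0.1277z^3+0.0898z^4+0.0679z^5-0.0268z^6 .$$
Thus $\Pi_{10}(1)<0.915$, $\Pi_{10}(\frac56)<0.654$ and $\Pi_{10}(0)=0$. The function $\log(1+\sqrt v)$ is concave, and its tangents at $v=\frac1{16}$ and $v=\frac14$ give
$$\log(1+\sqrt v)\le\min\big\{0.124+1.6\,v,\ 0.239+\tfrac23v\big\}.$$
Use the first bound on $[0,\frac16]$ and the second on $[\frac16,1]$. On each interval, its sum with $\Pi_{10}(1-v)$ is convex. The four endpoint values are less than $1.039$, $1.045$, $1.005$ and $0.906$. Hence $\kappa_{10}<1.045-0.05<1$.
\end{proof}

\section{A Willmore-type inequality and the mean curvature flow}\label{sec:flow}

In this section $n\ge3$. The mean curvature vector $H$ of an $m$-varifold $V$ with weight $\mu$ is defined by $\int\Div_VY\,d\mu=-\int H\cdot Y\,d\mu$, so that $|H|=m$ on the unit sphere. We write $|\mu|$ for the total mass. For integral varifolds, $H$ is orthogonal to the tangent plane $\mu$-almost everywhere \cite[Chapter 5]{Br}.

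\begin{proposition}\label{willmore}
Let $V\neq0$ be a compactly supported integral $m$-varifold in $\R^n$ with $H\in L^2(\mu)$. Then
$$\int|H|^2d\mu\ \ge\ m^2\,|\Sp^m|^{\frac2m}\,|\mu|^{\frac{m-2}m}.$$
\end{proposition}

For $m=2$ this is Willmore's inequality; see \cite[Appendix]{KS} for varifolds. We do not know a reference for $m\ge3$. The proof below uses conformal test functions in the manner of \cite{LY,FL}, together with an estimate of Reilly \cite{Re}.

\begin{proof}
Let $m\ge3$.

\textit{Step 1: conformal invariance.} Regard $V$ as a varifold in $\R^{n+1}$, and put
$$\mathcal A_V(f)\coloneqq\int\Big(\frac{4m}{m-2}|\nabla^Vf|^2+|H|^2f^2\Big)\,d\mu .$$
Consider a M\"obius transformation of $\R^{n+1}$ with conformal factor $e^\varphi$, regular near the support of $V$, and let $V'$ be the image of $V$. At corresponding points, $d\mu'=e^{m\varphi}d\mu$ and $|H'|=e^{-\varphi}|H-m\nabla^\perp\varphi|$. The Euclidean Hessian of $\varphi$ is $d\varphi\otimes d\varphi-\frac12|d\varphi|^2\,\mathrm{Id}$. Testing the first variation of $V$ with $f^2$ times the Euclidean gradient of $\varphi$ therefore gives
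$$\int f^2|H-m\nabla^\perp\varphi|^2d\mu=\int\Big(f^2|H|^2+4mf\,\nabla^Vf\cdot\nabla^V\varphi-m(m-2)f^2|\nabla^V\varphi|^2\Big)d\mu .$$
It follows that $\mathcal A_{V'}(e^{-\frac{m-2}2\varphi}f)=\mathcal A_V(f)$.

\textit{Step 2: a supersolution.} For $X\in\Hy$ define
$$W(X)\coloneqq\mathcal A_V\big(Q(X,\cdot)^{-\frac{m-2}2}\big)>0,\qquad J(X)\coloneqq\int Q(X,z)^{-m}d\mu(z).$$
Fix $X$, and let $V'$ be the image of $V$ under $\omega_X$. Then $|\mu'|=J(X)$. By Step 1 and \eqref{shift}, at distance $\tau$ from $X$ in the direction $e$ the function $W$ equals
$$\mathcal A_{V'}\big((\cosh\tau-\sinh\tau\;e\cdot\omega)^{-\frac{m-2}2}\big).$$
In particular $W(X)=\int|H'|^2d\mu'$. Differentiate at $\tau=0$ and sum over $m+2$ orthonormal directions, using $|\omega|=1$ and $\sum_e|\nabla^{V'}(e\cdot\omega)|^2=m$. With $\xi\coloneqq W^{-1}\int|H'|^2\omega\,d\mu'$, we obtain
$$\nabla W=(m-2)W\xi,\qquad \Delta W=(m-2)\big(2m^2J-3W\big).$$
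The first variation along $\omega-\xi$ and the Cauchy--Schwarz inequality give
$$mJ=-\int H'\cdot(\omega-\xi)\,d\mu'\le J^{\frac12}\big(W(1-|\xi|^2)\big)^{\frac12},$$
that is, $m^2J\le W(1-|\xi|^2)$. Hence $U\coloneqq W^{\frac m{m-2}}$ satisfies
$$\frac{\Delta U}U=m\Big(\frac{2m^2J}W-3\Big)+2m|\xi|^2\le-m .$$
The same differentiation shows that the gradient and Hessian of $U$ are $O(U)$.

\textit{Step 3: monotonicity.} Let $c_*\coloneqq\int_{\R^n}\big(\frac2{1+|\zeta|^2}\big)^md\zeta$, which is finite because $2m>n$. Put $N(y)\coloneqq(c_*y)^{-1}\int_{\R^n}U(x,y)\,dx$. We have $\int Q^{-m}dx=c_*y$ and $|\nabla_z\log Q|\le1/y$. So Minkowski's integral inequality gives
\begin{equation}\label{upper}
N(y)^{\frac{m-2}m}\le\int|H|^2d\mu+\frac{m(m-2)|\mu|}{y^2}.
\end{equation}
Integrating $\Delta U+mU\le0$ in $x$ yields $\D^2N\le(m-1)\D N$. Thus $y^{1-m}\D N$ is nonincreasing. If it were negative somewhere, $N$ would become negative for large $y$. Therefore $N$ is nondecreasing.

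\textit{Step 4: the limit $y\to0$.} By Fubini's theorem,
$$N(y)=\frac1{c_*}\int d\mu(z)\int_{\R^n}\frac UJ(z+y\zeta,y)\Big(\frac2{1+|\zeta|^2}\Big)^md\zeta .$$
At $\mu$-almost every $z$, the blow-ups of $V$ converge to a plane with multiplicity $\Theta\ge1$, and $\sup_rr^{-m}\mu(B(z,r))<\infty$. Let $\zeta^\perp$ be the component of $\zeta$ normal to this plane, and let $a\coloneqq(1+|\zeta^\perp|^2)^{-1/2}$. Discard the term $|H|^2f^2$ in $W$ and compute on the plane. As $y\to0$ we find
$$J(z+y\zeta,y)\to\Theta|\Sp^m|a^m,\qquad\liminf W(z+y\zeta,y)\ge\Theta\,m^2|\Sp^m|a^{m-2}.$$
By Fatou's lemma, $\liminf_{y\to0}N(y)\ge(m^2|\Sp^m|)^{\frac m{m-2}}|\mu|/|\Sp^m|$. By Step 3 this lower bound holds for $N(y)$ for every $y$. Letting $y\to\infty$ in \eqref{upper} concludes the proof.
\end{proof}

We use the weak mean curvature flow constructed by Stuvard and Tonegawa \cite{ST}, with the two phases $E$ and $\R^n\setminus\overline E$. Let $E$ be a bounded open set with smooth boundary. Then there are sets $E_\tau$ and a Brakke flow $V_\tau$ with weights $\mu_\tau$, for $\tau\ge0$, such that $E_0=E$, $|\mu_0|=P(E)$, and the following hold.
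\begin{enumerate}[label=(F\arabic*)]
\item For almost every $\tau$, the varifold $V_\tau$ is integral and $H\in L^2(\mu_\tau)$. For $\tau_1<\tau_2$,
$$|\mu_{\tau_2}|+\int_{\tau_1}^{\tau_2}\!\int|H|^2d\mu_\tau\,d\tau\le|\mu_{\tau_1}| .$$
\item The perimeter measure of $E_\tau$ is at most $\mu_\tau$.
\item For $\phi\in C^1_c(\R^n\times[0,\infty))$, with $\nu$ the outer normal to $E_\tau$,
$$\Big[\int_{E_\tau}\phi\,dx\Big]_{\tau_1}^{\tau_2}=\int_{\tau_1}^{\tau_2}\Big(\int_{E_\tau}\partial_\tau\phi\,dx+\int_{\partial^*E_\tau}\phi\,H\cdot\nu\,d\mathcal H^m\Big)d\tau .$$
\end{enumerate}
By comparison with spheres \cite{Br}, the supports of the $V_\tau$ stay in a fixed ball.

\begin{proposition}\label{flow}
Let $E$ be a bounded open set with smooth boundary and $P(E)=P(B)$. Then $G_E(r)\le G_B(r)$ for $0<r<2$.
\end{proposition}

\begin{proof}
\textit{Step 1: the ball.} Put $\Phi(v,a)\coloneqq\fint_{\Sp^m}|v+a\theta_1|\,d\theta$. This function is $1$-homogeneous, even in $v$ and nondecreasing in $|v|$. Since $n\ge3$, the density of $\theta_1$ is nonincreasing on $[0,1]$. Hence $\partial_v\Phi/v$ is nonincreasing for $v>0$, which means that $\Phi$ is concave as a function of $v^2$.

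Let $\lambda_*\coloneqq1-\sqrt{1-r^2/4}$. Define the increasing, absolutely continuous function $b\colon[0,\lambda_*]\to[0,r/2]$ by
$$(1-\lambda)^2=1-\frac{r^2}4+\Big(\frac r2-b(\lambda)\Big)^2 .$$
The condition that a given point belongs to the ball $B(b\theta,1-\lambda)$ is an affine inequality in $b$. Continue this family symmetrically up to $b=r$, where it reaches $B+r\theta$. Along the whole family, each point enters or leaves at most once. So the $L^1$-length of the family equals $|B\triangle(B+r\theta)|$, that is,
\begin{equation}\label{ballcost}
G_B(r)=2|\Sp^m|\int_0^{\lambda_*}(1-\lambda)^m\,\Phi\big(1,b'(\lambda)\big)\,d\lambda .
\end{equation}

\textit{Step 2: decay of the mass.} Write $|\mu_\tau|=|\Sp^m|R(\tau)^m$, so that $R(0)=1$. Let $v(\tau)\coloneqq(\fint|H|^2d\mu_\tau)^{1/2}$, with $v=0$ if $\mu_\tau=0$. As long as $R>0$, Proposition \ref{willmore} gives $v\ge m/R\ge m$ almost everywhere, and (F1) gives $-R'\ge Rv^2/m\ge v$. Since $R$ is nonincreasing,
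\begin{equation}\label{decay}
R(\tau)\le1-\lambda(\tau),\qquad\lambda(\tau)\coloneqq\int_0^\tau v .
\end{equation}
Let $\tau_*$ be the first time at which $\lambda(\tau)=\lambda_*$. If there is no such time, the flow vanishes in finite time, and we choose $\tau_*$ with $\mu_{\tau_*}=0$. Put $a(\tau)\coloneqq b(\lambda(\tau))$ and $F\coloneqq E_{\tau_*}$.

\textit{Step 3: the length of the path.} Apply (F3) to $\phi(x,\tau)=\phi_0(x+a(\tau)\theta)$ with $|\phi_0|\le1$. This is allowed by approximation, because $a$ is absolutely continuous. Taking the supremum over $\phi_0$ gives
$$|E\triangle(F+a(\tau_*)\theta)|\le\int_0^{\tau_*}\!\int_{\partial^*E_\tau}|H\cdot\nu+a'\,\theta\cdot\nu|\,d\mathcal H^m\,d\tau .$$
We may replace $a(\tau_*)$ by $r/2$. Indeed, either the two are equal, or $F$ has finite measure and zero perimeter, and is therefore null.

Now average over $\theta$. By (F2), Jensen's inequality and \eqref{decay},
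\begin{align*}
\fint_{\Sp^m}|E\triangle(F+\tfrac r2\theta)|\,d\theta&\le\int_0^{\tau_*}\!\int\Phi(|H|,a')\,d\mu_\tau\,d\tau\le\int_0^{\tau_*}|\mu_\tau|\,\Phi(v,a')\,d\tau\\
&\le|\Sp^m|\int_0^{\tau_*}(1-\lambda)^m\,\Phi\big(1,b'(\lambda)\big)\,v\,d\tau\le\tfrac12G_B(r).
\end{align*}
The last step is the change of variable $d\lambda=v\,d\tau$ and \eqref{ballcost}. The conclusion follows from the triangle inequality
$$|E\triangle(E+r\theta)|\le|E\triangle(F+\tfrac r2\theta)|+|E\triangle(F-\tfrac r2\theta)| .\qedhere$$
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{deficits} and \ref{covariogram}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{deficits}]
The bounds on $\kappa_n$ are Lemma \ref{numbers}. By scaling, assume $|E|=|B|$. Suppose first that $E$ is bounded and smooth. By Lemma \ref{schwarz}, we have $1-|\nabla\rho|^2\ge0$ and $y\le e^\rho$ in $\Hy$. So for $t<1$, \eqref{deficitseq} follows from Propositions \ref{formula} and \ref{weight}. Since $\delta_t(E)\to\delta_1(E)$ as $t\to1$ \cite{Da}, it also holds for $t=1$. For general $E$, use \eqref{approx} and the lower semicontinuity of $P_s$.
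\end{proof}

\begin{proof}[Proof of Theorem \ref{covariogram}]
For $r<2$, apply Proposition \ref{flow} to the sets in \eqref{approx}, rescaled to have perimeter $P(B)$, and pass to the limit. For $r\ge2$, the isoperimetric inequality gives $G_E(r)\le2|E|\le2|B|=G_B(r)$. The last assertion follows from
\begin{equation}\label{polar}
\int_E\int_{E^c}K(|x-y|)\,dx\,dy=\frac{|\Sp^m|}2\int_0^\infty G_E(r)K(r)\,r^m\,dr .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{almost}]
Let $\eta\coloneqq\frac st\,e^{\kappa_n(t-s)}$. By Theorem \ref{deficits} and Bernoulli's inequality,
$$1+\delta_s(E)\le1+\frac{n-s}{n-t}\,\eta\,\delta_t(E)\le\big(1+\eta\,\delta_t(E)\big)^{\frac{n-s}{n-t}} .$$
Therefore
\begin{equation}\label{ratio}
\frac{\F(E)}{\F(B)}=\frac{(1+\delta_t(E))^{\frac1{n-t}}}{(1+\delta_s(E))^{\frac1{n-s}}}\ge\left(\frac{1+\delta_t(E)}{1+\eta\,\delta_t(E)}\right)^{\frac1{n-t}} .
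\end{equation}
Since $\eta\le(2\sqrt n)^{t-s}$, this proves Corollary \ref{almost}.

In case $(i)$ we have $\kappa_n<1$, so $\alpha e^{-\kappa_n\alpha}$ is strictly increasing on $(0,1]$, and $\eta<1$. In case $(iii)$, $\eta<1$ follows from $\kappa_n<\log(2\sqrt n)$. In both cases \eqref{ratio} gives $\F(E)\ge\F(B)+c\min\{\delta_t(E),1\}$. Then \eqref{maineq} follows from \eqref{quantiso} and $A(E)\le2$.

In case $(ii)$ we may assume $n\ge3$, since $n=2$ falls under $(i)$. By scaling, assume $P(E)=P(B)$. By Theorem \ref{covariogram}, \eqref{polar} and $G_E\le2|E|$,
$$P_s(B)-P_s(E)\ge\frac{|\Sp^m|}2\int_2^\infty\big(G_B(r)-G_E(r)\big)\frac{dr}{r^{1+s}}\ge\frac{|\Sp^m|}{2^s\,s}\big(|B|-|E|\big).$$
On the other hand, $|E|=|B|\,(1+\delta_1(E))^{-n/m}$. So \eqref{quantiso} gives $|B|-|E|\ge cA(E)^2$, and \eqref{maineq} follows.
\end{proof}

\end{document}
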